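\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{definition}[equation]{Definition}
\numberwithin{equation}{subsection}

\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\ok}{\overline{k}}
\newcommand{\hF}{\widehat{F}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\lau}{(\!(t)\!)}
\newcommand{\pow}{[\![t]\!]}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\pol}{pol}
\DeclareMathOperator{\lc}{lc}
\DeclareMathOperator{\ord}{ord}

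\begin{document}

\title[Computing relations among periods of $t$-motives]{An algorithm for the algebraic relations among periods of $t$-motives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give an algorithm which computes the motivic Galois group of any rigid analytically trivial $t$-motive, and the ideal of all algebraic relations among its periods. In particular, equality, transcendence and algebraic independence of periods are decidable. This solves the function field analogue of a problem of Kontsevich and Zagier. The algorithm applies more generally to entire solutions of Frobenius difference equations at any place of the rational function field. As an application, we compute the relations among $v$-adic Carlitz multiple polylogarithms at places of degree one.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}
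Kontsevich and Zagier \cite[Problem~1]{KZ01} asked for an algorithm which decides whether two given periods are equal. One can ask for more, namely for an algorithm which finds all algebraic relations among finitely many given periods. Both problems are open for classical periods. Linear relations among $1$-periods were treated in \cite{SOW25}. For values of $E$-functions the stronger problem was solved by Fischler and Rivoal \cite{FR23}, using Hrushovski's algorithm \cite{Hru02} for differential Galois groups. Feng \cite{Fen18} extended Hrushovski's method to linear difference equations in characteristic zero.

We study these problems in positive characteristic. Let $q$ be a power of a prime $p$, let $k:=\Fq(\theta)$, and let $\ok$ be an algebraic closure of $k$. For a series $f=\sum a_it^i$ put $f^{(n)}:=\sum a_i^{q^n}t^i$. An effective (dual) $t$-motive is given by a matrix $\Phi\in\Mat_r(\ok[t])$ with $\det\Phi=c(t-\theta)^s$ and $c\neq0$. It is \emph{rigid analytically trivial} if
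\[
\Psi^{(-1)}=\Phi\Psi
\]
for some $\Psi\in\GL_r(\TT_\infty)$, where $\TT_\infty$ is the Tate algebra at the infinite place. The entries of $\Psi$ are then entire, and the entries of $\Psi(\theta)^{-1}$ are the \emph{periods}. Periods and logarithms of Drinfeld modules, special gamma values and multiple zeta values can all be expressed in terms of them. Papanikolas attached to $\Psi$ an algebraic group $\Gamma_\Psi\subset\GL_r$ over $\Fq(t)$, the motivic Galois group, and proved the analogue of Grothendieck's period conjecture.

\begin{theorem}[{\cite[Thm.~1.1.7]{Pap08}}]
The transcendence degree of $\ok(\Psi(\theta))$ over $\ok$ equals $\dim\Gamma_\Psi$.
\end{theorem}

It remains to find $\Gamma_\Psi$. This has been done for particular families; see \cite{Pap08,CY07,CP12}, and \cite{MN26,Mat26} for recent results on algebraic independence. There are also effective criteria for particular linear relations, such as the test for Eulerian multiple zeta values in \cite{CPY19}. To our knowledge, no procedure was known which finds $\Gamma_\Psi$, or even its dimension, for an arbitrary $t$-motive.

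The method of \cite{Hru02,Fen18} does not carry over. It rests on the fact that, in characteristic zero, a subgroup of $\GL_r$ generated by unipotent elements has degree bounded in terms of $r$. In characteristic $p$ this fails for the graphs of the powers of Frobenius in $\SL_2\times\SL_2$, and for the graphs of additive polynomials in $\Ga^2$.

\subsection{The main result}
Let $w$ be a place of $k$, finite or infinite. We write $\TT_w$ for the Tate algebra at $w$, $\|\cdot\|$ for its Gauss norm, and $\mathcal{E}_w$ for the ring of entire series (see \S\ref{Sec:Notation}). Let $\Phi\in\Mat_r(\ok[t])$ with $\det\Phi\neq0$, and let $\psi\in\TT_w^r$ satisfy $\psi^{(-1)}=\Phi\psi$. A \emph{presentation} of $\psi$ consists of $\Phi$ and a vector $\psi_0\in\ok[t]^r$ such that
\begin{equation}\label{Eq:Presentation}
\|\Phi\|^{q/(q-1)}\,\|\psi-\psi_0\|\leq 1/2.
\end{equation}
Every solution has a presentation, and is determined by it (Lemma~\ref{Lem:Zero}). Put $X=(X_1,\dots,X_r)$.

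\begin{theorem}\label{Thm:Main}
There is an algorithm which, given a presentation of $\psi$, does the following.
\begin{enumerate}
\item It computes generators of $\{P\in\ok(t)[X]\mid P(\psi)=0\}$.
\item Suppose that $\psi\in\mathcal{E}_w^r$. Given $\gamma\in\ok\setminus\overline{\mathbb{F}}_q$ with $\det\Phi(\gamma^{q^{-i}})\neq0$ for all $i\geq1$, it computes generators of $\{P\in\ok[X]\mid P(\psi(\gamma))=0\}$.
\end{enumerate}
\end{theorem}

No purity or semisimplicity is assumed. At the infinite place we obtain a solution of both problems above.

\begin{corollary}\label{Cor:Periods}
There is an algorithm which, given the matrix $\Phi$ of a rigid analytically trivial $t$-motive, finds a trivialization $\Psi$, equations for $\Gamma_\Psi$, and generators of the ideal of all $\ok$-algebraic relations among the periods. In particular, for finitely many given polynomial expressions in periods of such $t$-motives, one can decide whether they vanish and whether they are algebraically independent over $\ok$.
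\end{corollary}

For an application at finite places, put $L_i:=\prod_{j=1}^i(\theta-\theta^{q^j})$. For $\mathfrak{s}\in\mathbb{Z}_{>0}^n$, the Carlitz multiple polylogarithm
\[
\Li_{\mathfrak{s}}(\mathbf{u}):=\sum_{i_1>\cdots>i_n\geq0}\frac{u_1^{q^{i_1}}\cdots u_n^{q^{i_n}}}{L_{i_1}^{s_1}\cdots L_{i_n}^{s_n}}
\]
converges at a finite place $v$ if $|u_1|_v<1$ and $|u_j|_v\leq1$ for all $j$.

\begin{corollary}\label{Cor:vadic}
Let $v$ be a finite place of degree one. Given finitely many pairs $(\mathfrak{s},\mathbf{u})$ as above with $u_j\in\ok^\times$, one can compute the ideal of all $\ok$-algebraic relations among the $v$-adic values $\Li_{\mathfrak{s}}(\mathbf{u})$.
\end{corollary}

The main step concerns Galois representations. Let $K/k$ be a finite extension and let $B\in\GL_r(K(t))\cap\GL_r(K\pow)$. The equation $y^{(1)}=By$ defines a representation of the absolute Galois group of $K$ over $\Fq\lau$. Let $H_K$ be the Zariski closure of its image (see \S\ref{Sec:Monodromy}).

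\begin{theorem}\label{Thm:Group}
There is an algorithm which, given $K$ and $B$, computes a finite extension $K'/K$, a finite extension $F'$ of $\Fq(t)$ inside $\Fq\lau$, and a smooth connected subgroup $G\subset\GL_r$ over $F'$, such that $H_{K'}$ is conjugate to $G$ over an algebraic closure of $\Fq\lau$.
\end{theorem}

Our algorithms use exhaustive search. We prove that they terminate, but we give no bound for their running time.

\subsection{Strategy and Organization}
Groups $G$ which contain a conjugate of $H_{K'}$ can be listed one after another, and the correct one eventually appears. The difficulty is to recognize it, since a further relation of very large degree might exist. We show that a smooth subgroup of $G$ is equal to $G$ as soon as it passes three tests. It must have the same rank as $G$, it must satisfy no new equation up to an explicit degree, and it must map onto the largest vector group quotient of $G$. Each test has a finite witness. For the first we use eigenvalues of Frobenius elements, in the spirit of the Frobenius tori of Serre \cite{Ser00} (see also \cite{Pin97}). For the second we use the Galois image modulo $t^n$. For the third we run a Euclidean algorithm on polar parts. The Anderson--Brownawell--Papanikolas (ABP) criterion then takes us from functions to values.

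Section 2 fixes the notation and collects the tools. Section 3 contains the three tests and the proofs of the results above. The appendix proves two propositions used on the way, one on linear disjointness and one on algebraic groups.

\section{Preliminaries}

\subsection{Notation and the setup}\label{Sec:Notation}
\begin{itemize}
\setlength{\leftskip}{0.8cm}
\item[$\mathbb{C}_w$] := the completion of an algebraic closure of $k_w$, with a fixed embedding $\ok\hookrightarrow\mathbb{C}_w$.
\item[$\TT_w$] := $\{\sum a_it^i\in\mathbb{C}_w\pow\mid a_i\to0\}$, with the norm $\max_i|a_i|_w$.
\item[$\mathcal{E}_w$] := the ring of series in $\ok\pow$ which converge on all of $\mathbb{C}_w$ and whose coefficients generate a finite extension of $k_w$.
\item[$F$] := $\Fq(t)$.
\item[$\hF$] := $\Fq\lau$.
\item[$F^h$] := the algebraic closure of $F$ in $\hF$; it is separable over $F$.
\item[$\LL$] := $\ok\lau$.
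\item[$\tau$] := the automorphism $f\mapsto f^{(1)}$ of $\LL$ or $\mathbb{C}_w\lau$; its fixed field is $\hF$.
\end{itemize}

The norm of a matrix is the largest norm of an entry. The letter $K$ denotes a finite extension of $k$ in $\ok$, and $K^s$ its separable closure. The group $\Gal_K:=\Gal(K^s/K)$ acts on $\ok$, and coefficientwise on $\LL$. For $F\subset F'\subset\hF$, the compositum $KF'\subset\LL$ is the fraction field of $K\otimes F'$, and likewise for $\ok F'$. Unmarked tensor products are over $\Fq$. If $Z$ is an affine scheme or a morphism given by polynomials, then $Z^{(1)}$ is obtained by applying $\tau$ to their coefficients.

An element of $\ok$ or $F^h$ is specified by its minimal polynomial and an approximation which separates it from the other roots. We freely use the standard algorithms over finitely generated fields for factorization, elimination, radicals and primary decomposition \cite{Sei74}, as well as Gr\"obner bases.

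\begin{lemma}\label{Lem:Descent}
Let $\Delta$ be a group of automorphisms of a field $L$, with fixed field $L_0$.
\begin{enumerate}
\item A $\Delta$-stable $L$-subspace of $L^n$, or of a polynomial ring over $L$, is spanned by elements with coefficients in $L_0$.
\item A $\Delta$-stable subfield $L'$ is linearly disjoint from $L_0$ over $L'\cap L_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The reduced echelon basis of a subspace of $L^n$ is unique, hence fixed by $\Delta$. Filtering polynomials by degree gives (1). For (2), apply (1) to the space of $L'$-linear relations among given elements of $L_0$.
\end{proof}

We also need the following form of Greenberg's theorem, applied to the henselization of $\Fq[t]_{(t)}$.

\begin{theorem}[{\cite{Gre66}}]\label{Thm:Greenberg}
Let $F'\subset F^h$ be a finite extension of $F$. Every finitely generated $F'$-subalgebra $R\subset\hF$ admits an $F'$-algebra homomorphism to $F^h$.
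\end{theorem}

We call such a homomorphism a \emph{specialization}. Its image is a finite extension of $F'$. We can arrange that a given nonzero $u\in K\otimes R$ has nonzero image. To do so, write $u$ in an $\Fq$-basis of $K$ and adjoin to $R$ the inverse of a nonzero coordinate.

\subsection{ABP criterion}
At the infinite place the following theorem is due to Anderson, Brownawell and Papanikolas, and in this generality to Chang. At finite places it is due to Chen.

\begin{theorem}[{\cite[Thm.~3.1.1]{ABP04}, \cite[Thm.~1.2]{Cha09}, \cite[Thm.~2.2.2]{Che23}}]\label{Thm:ABP}
Let $\Phi\in\Mat_r(\ok[t])$ with $\det\Phi(0)\neq0$, and let $\psi\in\mathcal{E}_w^r$ satisfy $\psi^{(-1)}=\Phi\psi$. Suppose that $\gamma\in\ok\setminus\overline{\mathbb{F}}_q$ and that $\det\Phi(\gamma^{q^{-i}})\neq0$ for all $i\geq1$. Then every $\ok$-linear relation among the entries of $\psi(\gamma)$ is the value at $t=\gamma$ of a $\ok[t]$-linear relation among the entries of $\psi$.
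\end{theorem}

\subsection{The monodromy group}\label{Sec:Monodromy}
Fix $B=\sum B_it^i\in\GL_r(K(t))\cap\GL_r(K\pow)$. For $\Psi=\sum\Psi_nt^n$, the equation $\tau\Psi=B\Psi$ reads
\begin{equation}\label{Eq:Coefficients}
\Psi_n^{(1)}-B_0\Psi_n=B_1\Psi_{n-1}+\cdots+B_n\Psi_0\qquad(n\geq0).
\end{equation}
Each of these systems is finite \'etale, and the first has an invertible solution by Lang's theorem. So we may fix a solution $\Psi\in\GL_r(K^s\pow)$. The rule $\sigma\Psi=\Psi\rho(\sigma)$ defines a continuous representation
\[
\rho:\Gal_K\to\GL_r(\Fq\pow).
\]
By \eqref{Eq:Coefficients}, we can choose $\Psi$ so that $\Psi$ and the image of $\rho$ are computable modulo every power of $t$.

Let $H_K\subset\GL_r$ be the Zariski closure of $\rho(\Gal_K)$ over $\hF$. The Zariski closure of a set of rational points commutes with field extension, so $H_K$ is smooth. Its identity component $H$ does not change when $K$ is enlarged, and $H_K=H$ once $K$ is large enough.

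\begin{proposition}\label{Prop:Disjoint}
The fields $K\hF(\Psi)$ and $K\lau$ are linearly disjoint over $K\hF$.
\end{proposition}

This is a form of the Tate and semisimplicity theorems of Taguchi, Tamagawa and Stalder \cite{Tag95,Tam95,Sta10}. We need it for arbitrary $B$, so we give a short proof in the appendix.

\begin{corollary}\label{Cor:Orbit}
Let $z$ be a tuple of elements of $K\hF(\Psi)$. The polynomials over $K\hF$ which vanish at $z$ span the ideal of the orbit $\Gal_K\cdot z$ over $\LL$. In particular, the Zariski closure of $\Psi$ in $\GL_r$ over $K\hF$ becomes $\Psi H_K$ over $\LL$.
\end{corollary}

\begin{proof}
The ideal of the orbit is spanned by polynomials over $K^s\lau$. By Lemma~\ref{Lem:Descent} it is then spanned by polynomials over $K\lau$. Such a polynomial vanishes on the orbit exactly when it vanishes at $z$. Now apply Proposition~\ref{Prop:Disjoint}.
\end{proof}

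\section{Main results and their applications}

\subsection{Upper bounds for the monodromy group}
From now on $K$ may be any finite extension of the field over which $B$ is given.

\begin{definition}
A \emph{reduction} of $B$ is a tuple $(K,F',G,Z)$ with the following properties.
\begin{enumerate}
\item $F'$ is a field with $F\subset F'\subset\hF$, and $G\subset\GL_r$ is a smooth connected subgroup over $F'$.
\item $Z\subset\GL_r$ is a closed subscheme over $KF'$ which is a torsor under right multiplication by $G$.
\item $Z^{(1)}=BZ$.
\end{enumerate}
The reduction is \emph{finite} if $[F':F]<\infty$.
\end{definition}

Condition (2) says that $Z\neq\emptyset$, $ZG\subset Z$ and $Z^{-1}Z\subset G$ as schemes. For $[F':F]<\infty$ all the conditions are decidable. Hence we can list the finite reductions.

\begin{lemma}\label{Lem:Reduction}
\begin{enumerate}
\item For any reduction, $Y:=\Psi^{-1}Z_{\LL}$ descends to a $G$-torsor over $\hF$. If $g$ is a point of $Y$ over an algebraic closure of $\hF$, then $H':=g^{-1}H_Kg$ is contained in $G$.
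\item There is a finite reduction with $H'=G$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $Y^{(1)}=\Psi^{-1}B^{-1}BZ=Y$, so $Y$ descends by Lemma~\ref{Lem:Descent}. Any $\sigma\in\Gal_K$ fixes the equations of $Y$ and $Z$. Hence $Y=\rho(\sigma)^{-1}\Psi^{-1}Z=\rho(\sigma)^{-1}Y$. Since $Y=gG$, we get $g^{-1}\rho(\sigma)g\in G$. This proves (1).

For (2), take $K$ with $H_K=H$, and let $Z$ be the Zariski closure of $\Psi$ over $K\hF$. By Corollary~\ref{Cor:Orbit}, $(K,\hF,H,Z)$ is a reduction. Spread out $H$ to a smooth subgroup scheme of $\GL_r$ over a finitely generated $F$-algebra $R\subset\hF$, with connected fibers of dimension $\dim H$. After enlarging $R$, we may also spread out $Z$ to a torsor over $(K\otimes R)[1/u]$ for some $u\neq0$. We may assume that $B$ is invertible over this ring and that $Z^{(1)}=BZ$ holds after inverting $\tau(u)$ as well. Choose a specialization under which $u$ has nonzero image. Then $\tau(u)$ has nonzero image too, and we obtain a finite reduction with $\dim G=\dim H$. As $G$ is smooth and connected, (1) gives $H'=G$.
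\end{proof}

\subsection{A criterion for equality}
Let $G\subset\GL_r$ be a smooth connected group over an algebraically closed field of characteristic $p$, and let $S$ be a maximal torus. We write $\rk G:=\dim S$; the rank of a disconnected group is that of its identity component. Choose $e\geq1$ such that no nonzero weight of $S$ on $\mathfrak{gl}_r$ is divisible by $p^e$ in the character group of $S$, and put
\[
d(G):=r^3p^e.
\]
Let $G^\flat$ be the closed subgroup generated by all commutators and $p$-th powers, and put $s(G):=\dim G-\dim G^\flat$.

\begin{proposition}\label{Prop:Criterion}
Let $\chi:G\to\Ga^{s(G)}$ be a surjective homomorphism, and let $H'\subset G$ be a smooth closed subgroup. Suppose that
\begin{enumerate}
\item $\rk H'=\rk G$;
\item every polynomial of degree at most $d(G)$ in the matrix entries which vanishes on $H'$ vanishes on $G$;
\item $\chi(H')=\Ga^{s(G)}$.
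\end{enumerate}
Then $H'=G$.
\end{proposition}

The proof is in the appendix. We note here that the three invariants are computable when $G$ is given over a finite extension $F'$ of $F$. The rank is the dimension of the set of characteristic polynomials of elements of $G$. A torus of this dimension in $G$ is found by searching through conjugates of diagonal tori over an algebraic closure of $F'$, and this gives $d(G)$. Next, the set $\mathcal{C}:=\{[x,y]z^p\mid x,y,z\in G\}$ is irreducible and contains $1$. The closures of its powers therefore increase and are constant from the $(\dim G)$-th on. Their limit is a closed submonoid, hence a subgroup, and so it is $G^\flat$.

Moreover, a homomorphism $\chi$ as above exists over $F'$. Indeed, $G/G^\flat$ is smooth, connected, commutative and killed by $p$, so it is a vector group over the perfect closure of $F'$ \cite[App.~B.2]{CGP15}. It suffices to raise its coordinates to a high power of $p$.

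\subsection{The rank}
Write $B=C/b$ with $C\in\Mat_r(K[t])$, $b\in K[t]$ and $b(0)\neq0$. Call a place $\fp$ of $K$ \emph{good} if $C$ and $b$ have $\fp$-integral coefficients and $b(0)\det C(0)$ is a unit at $\fp$. At a good place the equations \eqref{Eq:Coefficients} are finite \'etale over the valuation ring. Thus $\rho$ is unramified and $\Psi$ has an invertible reduction. If the residue field has $q^n$ elements, a Frobenius element $\sigma_\fp$ acts on this reduction as $\tau^n$. Hence $\rho(\sigma_\fp)$ has the same characteristic polynomial as
\[
B^{(n-1)}\cdots B^{(1)}B\bmod\fp.
\]
This polynomial is computable, and its coefficients lie in $\mathbb{F}_{q^n}(t)\cap\hF=F$.

Let $\Sigma$ be a finite set of good places. For each $\fp\in\Sigma$ choose an ordering $\lambda_\fp=(\lambda_{\fp,1},\dots,\lambda_{\fp,r})$ of the eigenvalues of $\rho(\sigma_\fp)$, and put
\[
\Lambda:=\Bigl\{m\in\mathbb{Z}^r\Bigm|\prod_i\lambda_{\fp,i}^{m_i}\mbox{ is a root of unity for every }\fp\in\Sigma\Bigr\}.
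\]
This is a saturated sublattice, and it can be read off from the divisors of the eigenvalues. Let $\rk_\Sigma$ be the minimum of $r-\operatorname{rank}\Lambda$ over all choices of orderings.

\begin{lemma}\label{Lem:Rank}
We have $\rk_\Sigma\leq\rk H$ for every $\Sigma$, with equality for some $\Sigma$.
\end{lemma}

\begin{proof}
Let $T$ be a maximal torus of $H$ over an algebraic closure, with weights $\epsilon_1,\dots,\epsilon_r$ on the standard representation. Let $N:=[H_K:H]$. The semisimple part of $\rho(\sigma_\fp)^N$ is conjugate to some $x_\fp\in T$. Order the eigenvalues so that $\lambda_{\fp,i}^N=\epsilon_i(x_\fp)$. Then $\Lambda$ contains the lattice of relations among the $\epsilon_i$, which has corank $\dim T$. This gives the inequality.

Suppose that it is always strict. By compactness, we can order the eigenvalues at all good places so that $\Lambda$ has corank less than $\dim T$ for every $\Sigma$. A decreasing chain of saturated sublattices is eventually constant, so one lattice of corank less than $\dim T$ works for all $\fp$. The roots of unity which occur have degree at most $r!$ over $F$, so their orders are bounded. Hence all the $\lambda_\fp$ lie in an algebraic subgroup $D\subset\mathbb{G}_m^r$ with $\dim D<\dim T$.

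Let $W$ be the Zariski closure of the set of characteristic polynomials of elements of $D$. By Chebotarev's theorem and continuity, $W$ contains the characteristic polynomials of all elements of $\rho(\Gal_K)$. It therefore contains those of all elements of $H_K$. But the elements of $T$ already give a set of dimension $\dim T>\dim W$, a contradiction.
\end{proof}

\subsection{Additive characters}
Let $F'\subset F^h$ be a finite extension of $F$. We call $\mathbf{b}\in(\ok F')^s$ \emph{independent} if $P(\mathbf{b})\notin(\tau-1)\ok F'$ for every nonzero additive polynomial $P\in F'[X_1,\dots,X_s]$. The next proof uses an analogue of the discrete residues of \cite{CS12}, and a reduction of leading terms similar to that in \cite{DK02}.

\begin{lemma}\label{Lem:Euclid}
It is decidable whether a given $\mathbf{b}=(b_1,\dots,b_s)$ is independent.
\end{lemma}

\begin{proof}
The ring $\cO:=\ok\otimes F'$ is a Dedekind domain with fraction field $\ok F'$. Its maximal ideals correspond to the $\Fq$-embeddings $\iota:F'\to\ok$. Since $\iota(t)$ is transcendental over $\Fq$, the powers of $\tau$ permute them freely. As $F'/F$ is separable, the completion of $\cO$ at $\iota$ is $\ok[\![\pi]\!]$ with $\pi=t-\iota(t)$. By Hensel's lemma, $a\in F'$ maps to a series in $\iota(F')[\![\pi]\!]$ with constant term $\iota(a)$.

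For $b\in\ok F'$, let $\pol_\iota(b)$ be the sum of the polar parts at $\iota$ of all $\tau^nb$, $n\in\mathbb{Z}$. This sum is finite. The map $\pol_\iota$ is $F'$-linear and commutes with $p$-th powers. Now $\ok F'/\cO$ is the direct sum of the spaces of polar parts, and $\tau-1$ is surjective on $\cO$. Hence $b\in(\tau-1)\ok F'$ if and only if $\pol_\iota(b)=0$ for one $\iota$ in each $\tau$-orbit.

Let $\iota_1,\dots,\iota_l$ represent the orbits which contain a pole of some $b_i$. Replacing every $b_i$ by $b_i^p$ does not affect independence. So we may assume that the coefficients of all $\pol_{\iota_j}(b_i)$ lie in a finite separable extension $E_j$ of $\iota_j(F')$. Then $E:=\prod_jE_j$ is an \'etale $F'$-algebra. We must decide whether a nonzero additive polynomial over $F'$ annihilates the tuple of elements
\[
u_i:=(\pol_{\iota_j}(b_i))_j\in E(\!(\pi)\!)/E[\![\pi]\!].
\]

For $u\neq0$ let $\nu(u)\geq1$ be the order of the pole and $\lc(u)\in E$ the leading coeffic. For $a\in F'^\times$ we have $\nu(au^{p^j})=p^j\nu(u)$ and $\lc(au^{p^j})=a\lc(u)^{p^j}$. If some $u_i$ is zero, then $\mathbf{b}$ is not independent. Otherwise, look for a nonempty set $I$, elements $a_i\in F'^\times$ and integers $j_i\geq0$ such that
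\begin{equation}\label{Eq:Leading}
p^{j_i}\nu(u_i)\mbox{ is the same for all }i\in I,\qquad\sum_{i\in I}a_i\lc(u_i)^{p^{j_i}}=0.
\end{equation}
Elements of an \'etale $F'$-algebra are linearly dependent if and only if their $p$-th powers are. So if \eqref{Eq:Leading} has a solution, then taking $I$ minimal we find one with $j_{i_0}=0$ for some $i_0\in I$. This leaves finitely many linear systems to solve.

If there is no solution, then the terms with the highest pole in $P(u_1,\dots,u_s)$ cannot cancel for any $P\neq0$. Thus $\mathbf{b}$ is independent. If there is a solution, replace $u_{i_0}$ by $\sum_{i\in I}a_iu_i^{p^{j_i}}$ and start again. This substitution is an automorphism of $\Ga^s$ over $F'$, so it does not change the answer. It lowers $\nu(u_{i_0})$, so the process stops.
\end{proof}

Now let $(K,F',G,Z)$ be a finite reduction, and let $\chi:G\to\Ga^s$ be a homomorphism over $F'$. Torsors under $\Ga^s$ over a field are trivial, so there is a morphism $f:Z\to\mathbb{A}^s$ over $KF'$ satisfying the first of the identities
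\begin{equation}\label{Eq:Class}
f(zx)=f(z)+\chi(x),\qquad f^{(1)}(Bz)=f(z)+\mathbf{b}\qquad(z\in Z,\ x\in G).
\end{equation}
The difference $f^{(1)}(Bz)-f(z)$ is then $G$-invariant. Hence the second identity holds for a unique $\mathbf{b}\in(KF')^s$.

\begin{lemma}\label{Lem:Additive}
Let $H'$ be as in Lemma~\ref{Lem:Reduction}. Then $\chi(H')=\Ga^s$ if and only if $\mathbf{b}$ is independent.
\end{lemma}

\begin{proof}
Choose $f_Y:Y\to\mathbb{A}^s$ over $\hF$ with the same equivariance as $f$. The map $x\mapsto f(\Psi x)-f_Y(x)$ on $Y$ is $G$-invariant, so it is a constant $y\in K\hF(\Psi)^s$. Apply $\tau$ and $\sigma\in\Gal_K$ to its coefficients, and in the second case evaluate at $x=g$. We find
\[
\tau y=y+\mathbf{b},\qquad\sigma y=y+\chi(g^{-1}\rho(\sigma)g).
\]
The vectors $\sigma y-y$ are fixed by $\tau$. So they form a subgroup of $\hF^s$, whose Zariski closure is $\chi(H')$.

Suppose that $P(\mathbf{b})=\tau c-c$, where $P\neq0$ is additive over $F'$ and $c\in\ok F'$. Then $P(y)-c\in\hF$. Hence $P(\sigma y-y)=\sigma c-c$ takes only finitely many values, and $\chi(H')\neq\Ga^s$.

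Conversely, suppose that $\chi(H')\neq\Ga^s$. Then a nonzero additive polynomial $P$ vanishes at all $\sigma y-y$. This is an $\hF$-linear condition on the coefficients of $P$, so we may take them in $\hF$. The element $c:=P(y)$ is fixed by $\Gal_K$. By Proposition~\ref{Prop:Disjoint} it lies in $K\lau\cap K\hF(\Psi)=K\hF$, and it satisfies $\tau c-c=P(\mathbf{b})$.

Choose a specialization over $F'$ which kills neither $P$ nor a denominator of $c$. We obtain the same equation with $P\neq0$ over a finite extension $F''/F'$ and with $c\in KF''=KF'\otimes_{F'}F''$. Expanding it in an $F'$-basis of $F''$ shows that $\mathbf{b}$ is not independent.
\end{proof}

\subsection{Computing the group}
For a closed subscheme $V\subset\GL_r$, let $h_d(V)$ be the dimension of the space of functions on $V$ given by polynomials of degree at most $d$. It is computable from the equations of $V$, and it is unchanged by conjugation and by field extension. Note that $h_d(H_K)$ is the rank of the matrix
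\[
M_d:=\bigl(\mu(\rho(\sigma))\bigr)_{\sigma,\mu},
\]
where $\sigma$ runs over $\Gal_K$ and $\mu$ over the monomials of degree at most $d$.

\begin{proof}[Proof of Theorem~\ref{Thm:Group}]
A \emph{certificate} is a finite reduction $(K,F',G,Z)$ together with the following data.
\begin{enumerate}
\item A finite set $\Sigma$ of good places with $\rk_\Sigma=\rk G$.
\item An integer $n$ such that $M_{d(G)}$ has a minor of size $h_{d(G)}(G)$ which is nonzero modulo $t^n$.
\item A surjective homomorphism $\chi:G\to\Ga^{s(G)}$ over $F'$, and $f$ and $\mathbf{b}$ satisfying \eqref{Eq:Class}, with $\mathbf{b}$ independent.
\end{enumerate}
These are finite data, and it is decidable whether they form a certificate. For (2) we only need the image of $\rho$ modulo $t^n$, and for (3) we use Lemma~\ref{Lem:Euclid}. The algorithm lists all candidates and stops at the first certificate.

Given a certificate, let $H'\subset G$ be as in Lemma~\ref{Lem:Reduction}. By Lemma~\ref{Lem:Rank} we have $\rk H'=\rk G$. By (2) we have $h_{d(G)}(H')\geq h_{d(G)}(G)$, which is the second hypothesis of Proposition~\ref{Prop:Criterion}. The third holds by Lemma~\ref{Lem:Additive}. Hence $H'=G$, and the output is correct.

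For termination, take a finite reduction with $H'=G$, as in Lemma~\ref{Lem:Reduction}(2). Lemma~\ref{Lem:Rank} provides (1). The matrix $M_{d(G)}$ has rank $h_{d(G)}(G)$, which provides (2). We have seen that $\chi$, $f$ and $\mathbf{b}$ exist, and $\mathbf{b}$ is independent by Lemma~\ref{Lem:Additive}. So a certificate exists.
\end{proof}

\subsection{Computing the relations}

\begin{lemma}\label{Lem:Zero}
From a presentation of $\psi$ one can compute $\psi$ to any precision in the Gauss norm. Given $P\in\ok(t)[X]$, one can decide whether $P(\psi)=0$.
\end{lemma}

\begin{proof}
Put $\psi_{n+1}:=\Phi^{(1)}\psi_n^{(1)}$ and $\eta_n:=\|\Phi\|^{q/(q-1)}\|\psi-\psi_n\|$. Since $\psi=\Phi^{(1)}\psi^{(1)}$, we have $\eta_{n+1}\leq\eta_n^q$. With \eqref{Eq:Presentation} this gives the first assertion.

Let $y:=P(\psi)$. Each $\tau^iy$ is a computable $\ok(t)$-linear combination of the monomials in $\psi$ of degree at most $\deg P$. So we can find a nontrivial linear relation among the $\tau^iy$. After applying a power of $\tau^{-1}$ and dividing, it takes the form $y=\sum_{i\geq1}a_i\tau^iy$. Put $A:=\max(1,\|a_1\|,\|a_2\|,\dots)$. If $0<\|y\|<1$, then $\|y\|\leq A\|y\|^q$. Hence either $y=0$ or $\|y\|\geq1/A$, and a good enough approximation tells us which.
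\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Main}]
We first arrange that $\det\Phi(0)\neq0$. Choose $n$ and $\zeta\in\mathbb{F}_{q^n}$ such that no $\Fq$-conjugate of $\zeta$ is a zero of $\det\Phi$. Replace $\Phi$ by $\Phi^{(1-n)}\cdots\Phi^{(-1)}\Phi$, then $q$ by $q^n$, $t$ by $t+\zeta$, and $\gamma$ by $\gamma-\zeta$. The hypothesis on $\gamma$ is preserved.

Put $B:=(\Phi^{(1)})^{-1}$, so that $\tau\psi=B\psi$, and let $\Psi$ be as in \S\ref{Sec:Monodromy}. Then $\psi=\Psi c$ with $c\in\Fq\pow^r$. In particular the coefficients of $\psi$ are algebraic, so the translation also preserves the hypothesis $\psi\in\mathcal{E}_w^r$. By Theorem~\ref{Thm:Group} we compute a field $K$ for which $H_K$ is connected, and the degree $\delta$ of the closure of $H_K$ in $\Mat_r$. Let $I_K\subset K(t)[X]$ be the ideal of relations of $\psi$.

We claim that the fixed field of $\tau$ in $\Frac\TT_w$ is $F$. Indeed, a nonzero fixed element has Gauss norm $1$. Its residue in $\overline{\mathbb{F}}_q(t)$ is fixed, and so lies in $F$. Subtracting the residue leaves a fixed element of norm less than $1$, which must be zero.

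By Lemma~\ref{Lem:Descent}(2), the fields $\Frac\TT_w$ and $\hF$ are therefore linearly disjoint over $F$. Hence $K(t)(\psi)$ and $K\hF$ are linearly disjoint over $K(t)$. Together with Corollary~\ref{Cor:Orbit}, this gives
\begin{equation}\label{Eq:Ideal}
I_K\cdot\LL[X]=\{P\in\LL[X]\mid P(\sigma\psi)=0\mbox{ for all }\sigma\in\Gal_K\}.
\end{equation}
The variety defined by $I_K$ is thus geometrically reduced, and over $\LL$ it is the closure of $\Psi H_Kc$. It is the closure of a linear image of $H_K$, so it is geometrically irreducible of degree at most $\delta$ \cite[Lem.~2]{Hei83}. An irreducible variety of degree at most $\delta$ is the zero set of polynomials of degree at most $\delta$ \cite[Prop.~3]{Hei83}. Consequently, $I_K$ is the radical of the ideal generated by its part $I_{K,\leq\delta}$ of degree at most $\delta$.

We now compute this finite-dimensional space. Modulo any power of $t$, the equation $\tau y=By$ has finitely many solutions, and Lemma~\ref{Lem:Zero} tells us which of them is $\psi$. So we know $\psi$ and its Galois conjugates exactly modulo any power of $t$. By \eqref{Eq:Ideal}, the codimension of $I_{K,\leq\delta}$ is the rank of the matrix $(\mu(\sigma\psi))_{\sigma,\mu}$, where $\mu$ runs over the monomials of degree at most $\delta$. Run two searches in parallel. The first finds linearly independent elements of $I_{K,\leq\delta}$, using the zero test of Lemma~\ref{Lem:Zero}. The second finds nonzero minors of the matrix. At some point, the number of relations found and the size of a minor add up to the number of monomials. We then have a basis of $I_{K,\leq\delta}$, and taking the radical gives $I_K$.

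The ideal $I_K\cdot\ok(t)[X]$ is prime. It is contained in the ideal $I$ of relations of $\psi$ over $\ok(t)$ and has the same dimension, so it equals $I$. This proves (1).

For (2), let $P\in\ok[X]$ have degree $m$ and vanish at $\psi(\gamma)$. The vector $(1\oplus\psi)^{\otimes m}$ and the matrix $(1\oplus\Phi)^{\otimes m}$ satisfy the hypotheses of Theorem~\ref{Thm:ABP}, because the determinant of the latter is a power of $\det\Phi$. So $P$ is the value at $t=\gamma$ of an element of $I\cap\ok[t,X]$. Conversely, every such value vanishes at $\psi(\gamma)$. We compute generators of $I\cap\ok[t,X]$ with Gr\"obner bases and put $t=\gamma$.
\end{proof}

\subsection{Periods and polylogarithms}

\begin{proof}[Proof of Corollary~\ref{Cor:Periods}]
For $\Psi_0\in\Mat_r(\ok[t])$, put $\varepsilon:=\|\Phi^{(1)}\Psi_0^{(1)}-\Psi_0\|$ and $a:=\det\Psi_0(0)$. Search for $\Psi_0$ such that
\[
\|\Phi\|^{q/(q-1)}\varepsilon\leq\tfrac12,\qquad\varepsilon\max(\varepsilon,\|\Psi_0\|)^{r-1}<|a|_\infty,\qquad\|\det\Psi_0-a\|<|a|_\infty.
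\]
Any sufficiently good approximation of a trivialization qualifies, so the search ends. The iteration in the proof of Lemma~\ref{Lem:Zero} then converges to a solution $\Psi$ with $\|\Psi-\Psi_0\|\leq\varepsilon$. We have $\|\det\Psi-a\|<|a|_\infty$, so $\Psi\in\GL_r(\TT_\infty)$. Since $\det\Phi(0)\neq0$, a solution in $\TT_\infty$ has entries in $\mathcal{E}_\infty$ \cite[Prop.~3.1.3]{ABP04}.

Stack the columns of $\Psi$ into one vector, and apply Theorem~\ref{Thm:Main} to $\Phi^{\oplus r}$ with $\gamma=\theta$. Part (2) gives the relations of $\Psi(\theta)$, and elimination gives those of its inverse. Part (1) gives the Zariski closure $Z_\Psi\subset\GL_r$ of $\Psi$ over $\ok(t)$. This is a torsor under right multiplication by $\Gamma_\Psi$ \cite[Thm.~4.2.11]{Pap08}. So over $\ok(t)$, the group $\Gamma_\Psi$ is the scheme-theoretic image of $Z_\Psi\times Z_\Psi$ under $(z,z')\mapsto z^{-1}z'$. The reduced Gr\"obner basis of this image has coefficients in $F$ and defines $\Gamma_\Psi$. The last assertion follows by taking direct sums and eliminating.
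\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor:vadic}]
Let $\varpi$ be the monic generator of $v$. For each pair $(\mathfrak{s},\mathbf{u})$, Chen \cite[\S3.2]{Che23} constructs a polynomial matrix $\Phi$ with $\det\Phi=t^a(1-\varpi t)^b$ and a solution $\psi$ with entries in $\mathcal{E}_v$. The first entry of $\psi(\varpi^{-1})$ is nonzero, and the last entry divided by the first is $\Li_{\mathfrak{s}}(\mathbf{u})$. The entries of $\psi$ are explicit series, and truncating them gives a presentation. Apply Theorem~\ref{Thm:Main}(2) to the direct sum of these systems with $\gamma=\varpi^{-1}$, and pass to the quotients by elimination.
\end{proof}

\appendix
\section{}

\subsection{Proof of Proposition~\ref{Prop:Disjoint}}
Let $\mathcal{X}$ be the smooth projective curve with function field $K$. Degrees and dimensions of cohomology are taken over $\Fq$. Call $y\in K^s\pow$ \emph{bounded} if there is an effective divisor $D$ on $\mathcal{X}$ such that $\ord_\fp(a)\geq-\ord_\fp(D)$ for every coefficient $a$ of $y$, every place $\fp$, and every extension of $\ord_\fp$ to $K^s$. The bounded series form a ring which contains $K\otimes\Fq\pow$.

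\begin{lemma}\label{Lem:Siegel}
If bounded series $y_1,\dots,y_m$ are linearly dependent over $K\lau$, then they are linearly dependent over $K\hF$.
\end{lemma}

\begin{proof}
Choose one divisor $D$ for all the $y_i$, and put
\[
S_n:=\Bigl\{c\in(K[t]/t^n)^m\Bigm|\sum_ic_iy_i\equiv0\bmod t^n\Bigr\}\subset K^{mn}.
\]
There is an exact relation $c\in K\pow^m$ with $c(0)\neq0$. Its multiples by $1,t,\dots,t^{n-1}$ show that $\dim_KS_n\geq n$. Let $\mathcal{S}_n\subset\cO_{\mathcal{X}}^{mn}$ be the saturated subbundle with generic fiber $S_n$.

The space $S_n$ is defined by $n$ linear forms whose coefficients are coefficients of the $y_i$. By Lemma~\ref{Lem:Descent}, $S_n\otimes_KK^s$ is the common kernel of their Galois conjugates. Choose $l:=mn-\dim_KS_n$ independent forms among these conjugates, and a finite cover $\phi:\mathcal{X}'\to\mathcal{X}$ over which they are defined. They give an injection
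\[
\phi^*(\cO_{\mathcal{X}}^{mn}/\mathcal{S}_n)\to\phi^*\cO_{\mathcal{X}}(D)^l
\]
of bundles of rank $l$. Comparing degrees gives $\deg\mathcal{S}_n\geq-mn\deg D$.

Fix a divisor $D'$ with $\deg D'+\chi(\cO_{\mathcal{X}})\geq m\deg D+1$, where $\chi$ is the Euler characteristic. By the Riemann--Roch theorem,
\[
\dim H^0(\mathcal{S}_n(D'))\geq-mn\deg D+n(m\deg D+1)=n.
\]
Put $V:=H^0(\cO_{\mathcal{X}}(D'))^m$, so that $H^0(\mathcal{S}_n(D'))\subset V[t]/t^n$. Given $j\geq1$, take $n:=j\dim V+1$. The multiples of $t^{n-j}$ in $V[t]/t^n$ form a space of dimension $n-1$. So some section of $\mathcal{S}_n(D')$ is not divisible by $t^{n-j}$. Removing the power of $t$ which divides it, we obtain $c\in V[t]$ with
\[
c(0)\neq0,\qquad\sum_ic_iy_i\equiv0\bmod t^j.
\]
As $V$ is finite, $V\pow=V\otimes\Fq\pow$ is compact. A limit point of these vectors as $j\to\infty$ is a nontrivial relation over $K\otimes\Fq\pow$.
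\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop:Disjoint}]
Suppose that $\tau y=Cy$, where $C$ has entries in $K[t]$ and $y$ has entries in $K^s\pow$. Fix a place of $K^s$, and let $M$ be the largest absolute value of a coefficient of $y$ of index at most $n$. Then $M^q\leq\|C\|M$, where $\|C\|$ is the Gauss norm at that place. Hence the entries of $y$ are bounded.

Choose $b\in K[t]$ with $b(0)\neq0$ such that $bB$ is a polynomial matrix, and choose $\omega\in K^s\pow^\times$ with $\tau\omega=b\omega$. By the above, $\omega$ and the entries of $\omega\Psi$ are bounded. Take finitely many elements of $K\hF(\Psi)$. After multiplication by a common denominator, they are polynomials in the entries of $\Psi$ over $K\otimes\Fq\pow$. After multiplication by a power of $\omega$, they are bounded. A common nonzero factor does not affect linear relations, so Lemma~\ref{Lem:Siegel} gives the result.
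\end{proof}

\subsection{Proof of Proposition~\ref{Prop:Criterion}}
Put $s:=s(G)$. The maximal tori of $G$ are conjugate, so by (1) we may assume that $S\subset H'$. Let $\mathfrak{h}\subset\mathfrak{g}$ be the Lie algebras of $H'$ and $G$. A subscript $e$ denotes the kernel of the $e$-th power of Frobenius.

We first show that $G$ normalizes $H'_e$. The coordinate ring of $(\GL_r)_e$ is the polynomial ring in the entries $U_{ij}$ of $X-1$, where $X$ is the generic matrix, modulo the $U_{ij}^{p^e}$. It is spanned by monomials of degree at most $m:=r^2p^e$. So the matrix coefficients of the conjugation action of $\GL_r$ on it, multiplied by $\det^m$, are polynomials of degree at most $rm=d(G)$. The ideal of $H'_e$ is a subspace stable under $H'$. By (2), it is stable under $G$.

Thus $G/H'_e$ is a group, and $S_e\subset H'_e$ acts trivially on it by conjugation. The space $\mathfrak{g}/\mathfrak{h}$ embeds in its Lie algebra. Hence every weight of $S$ on $\mathfrak{g}/\mathfrak{h}$ is trivial on $S_e$, that is, divisible by $p^e$. By the choice of $e$, these weights are zero. So $\mathfrak{h}$ contains every weight space of $\mathfrak{g}$ of nonzero weight.

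Choose a cocharacter $\lambda$ of $S$ which pairs nontrivially with every nonzero weight. By \cite[Prop.~2.1.8]{CGP15} there are smooth connected subgroups $U_G(\pm\lambda)$ whose Lie algebras are the sums of the positive and of the negative weight spaces. They are functorial in $G$, they are normalized by the centralizer $Z_G(S)$, and $U_G(-\lambda)Z_G(S)U_G(\lambda)$ is open in $G$. Let $H^\circ$ be the identity component of $H'$. Comparing Lie algebras gives $U_{H^\circ}(\pm\lambda)=U_G(\pm\lambda)$. Hence $H^\circ$ contains the subgroup $N$ generated by $S$ and $U_G(\pm\lambda)$. This subgroup is normalized by $Z_G(S)$, so it is normal in $G$. The quotient $G/N$ has rank zero and is therefore unipotent.

Suppose that $H^\circ\neq G$. Let $M$ be maximal among the proper smooth connected subgroups of $G$ which contain $H^\circ$. In a connected unipotent group, the normalizer of a proper closed subgroup has larger dimension than that subgroup. Applying this in $G/N$, we see that $M$ is normal in $G$. The nontrivial connected unipotent group $G/M$ maps onto $\Ga$. This gives a nontrivial homomorphism $G\to\Ga$ which kills $H^\circ$, and which necessarily kills $G^\flat$.

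On the other hand, $G^\flat\subset\ker\chi$, and $\chi(H^\circ)=\Ga^s$ by (3). Hence
\[
\dim(H^\circ G^\flat)\geq s+\dim G^\flat=\dim G,
\]
so that $H^\circ G^\flat=G$. This contradiction shows that $H'=G$.\qed

\begin{thebibliography}{999999}

\bibitem[ABP04]{ABP04}
G. W. Anderson, W. D. Brownawell and M. A. Papanikolas, \textit{Determination of the algebraic relations among special $\Gamma$-values in positive characteristic}, Ann. of Math. (2) \textbf{160} (2004), 237--313.

\bibitem[Cha09]{Cha09}
C.-Y. Chang, \textit{A note on a refined version of Anderson--Brownawell--Papanikolas criterion}, J. Number Theory \textbf{129} (2009), 729--738.

\bibitem[CP12]{CP12}
C.-Y. Chang and M. A. Papanikolas, \textit{Algebraic independence of periods and logarithms of Drinfeld modules}, J. Amer. Math. Soc. \textbf{25} (2012), 123--150.

\bibitem[CPY19]{CPY19}
C.-Y. Chang, M. A. Papanikolas and J. Yu, \textit{An effective criterion for Eulerian multizeta values in positive characteristic}, J. Eur. Math. Soc. \textbf{21} (2019), 405--440.

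\bibitem[CY07]{CY07}
C.-Y. Chang and J. Yu, \textit{Determination of algebraic relations among special zeta values in positive characteristic}, Adv. Math. \textbf{216} (2007), 321--345.

\bibitem[CS12]{CS12}
S. Chen and M. F. Singer, \textit{Residues and telescopers for bivariate rational functions}, Adv. in Appl. Math. \textbf{49} (2012), 111--133.

\bibitem[Che23]{Che23}
Y.-T. Chen, \textit{A $v$-adic variant of Anderson--Brownawell--Papanikolas linear independence criterion and its application}, arXiv preprint, 2023.

\bibitem[CGP15]{CGP15}
B. Conrad, O. Gabber and G. Prasad, \textit{Pseudo-reductive groups}, 2nd ed., Cambridge University Press, 2015.

\bibitem[DK02]{DK02}
L. van den Dries and F.-V. Kuhlmann, \textit{Images of additive polynomials in $\Fq\lau$ have the optimal approximation property}, Canad. Math. Bull. \textbf{45} (2002), 71--79.

\bibitem[Fen18]{Fen18}
R. Feng, \textit{On the computation of the Galois group of linear difference equations}, Math. Comp. \textbf{87} (2018), 941--965.

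\bibitem[FR23]{FR23}
S. Fischler and T. Rivoal, \textit{Effective algebraic independence of values of $E$-functions}, Math. Z. \textbf{305} (2023).

\bibitem[Gre66]{Gre66}
M. J. Greenberg, \textit{Rational points in Henselian discrete valuation rings}, Publ. Math. IH\'ES \textbf{31} (1966), 59--64.

\bibitem[Hei83]{Hei83}
J. Heintz, \textit{Definability and fast quantifier elimination in algebraically closed fields}, Theoret. Comput. Sci. \textbf{24} (1983), 239--277.

\bibitem[Hru02]{Hru02}
E. Hrushovski, \textit{Computing the Galois group of a linear differential equation}, Banach Center Publ. \textbf{58} (2002), 97--138.

\bibitem[KZ01]{KZ01}
M. Kontsevich and D. Zagier, \textit{Periods}, in: Mathematics Unlimited -- 2001 and Beyond, Springer, 2001, 771--808.

\bibitem[Mat26]{Mat26}
D. Matsuzuki, \textit{Algebraic independence of $v$-adic Carlitz multiple polylogarithms via period interpretations}, arXiv:2611.25267.

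\bibitem[MN26]{MN26}
A. Maurischat and C. Namoijam, \textit{Algebraic independence of periods of Anderson modules and their hyperderivatives}, arXiv:2609.24699.

\bibitem[Pap08]{Pap08}
M. A. Papanikolas, \textit{Tannakian duality for Anderson--Drinfeld motives and algebraic independence of Carlitz logarithms}, Invent. Math. \textbf{171} (2008), 123--174.

\bibitem[Pin97]{Pin97}
R. Pink, \textit{The Mumford--Tate conjecture for Drinfeld modules}, Publ. Res. Inst. Math. Sci. \textbf{33} (1997), 393--425.

\bibitem[Sei74]{Sei74}
A. Seidenberg, \textit{Constructions in algebra}, Trans. Amer. Math. Soc. \textbf{197} (1974), 273--313.

\bibitem[Ser00]{Ser00}
J.-P. Serre, \textit{Lettres \`a Ken Ribet du 1/1/1981 et du 29/1/1981}, in: \OE uvres, vol.~IV, Springer, 2000.

\bibitem[SOW25]{SOW25}
E. C. Sert\"oz, J. Ouaknine and J. Worrell, \textit{Computing transcendence and linear relations of $1$-periods}, arXiv preprint, 2025.

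\bibitem[Sta10]{Sta10}
N. Stalder, \textit{The semisimplicity conjecture for $A$-motives}, Compos. Math. \textbf{146} (2010), 561--598.

\bibitem[Tag95]{Tag95}
Y. Taguchi, \textit{The Tate conjecture for $t$-motives}, Proc. Amer. Math. Soc. \textbf{123} (1995), 3285--3287.

\bibitem[Tam95]{Tam95}
A. Tamagawa, \textit{The Tate conjecture and the semisimplicity conjecture for $t$-modules}, RIMS K\^oky\^uroku \textbf{925} (1995), 89--94.

\end{thebibliography}

\end{document}
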